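\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\IA}{\mathbb A}\newcommand{\IC}{\mathbb C}
\newcommand{\IG}{\mathbb G}\newcommand{\IH}{\mathbb H}
\newcommand{\IP}{\mathbb P}\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\kl}{\mathcal L}\newcommand{\ko}{\mathcal O}
\newcommand{\kq}{\mathcal Q}\newcommand{\ks}{\mathcal S}
\newcommand{\ku}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}\newcommand{\ff}{\mathfrak f}
\newcommand{\fo}{\mathfrak o}\newcommand{\fp}{\mathfrak p}
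\newcommand{\fq}{\mathfrak q}\newcommand{\fD}{\mathfrak D}
\newcommand{\fW}{\mathfrak W}\newcommand{\sH}{\mathsf H}
\newcommand{\vacuum}{\mathbf 1}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}\newcommand{\rk}{\mathrm{rk}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Lehn's Formula in Arbitrary Rank and\\
the Cohomology of Quot Schemes of Points on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We extend Lehn's formula for the derivatives of Nakajima's operators from
ideal sheaves to torsion free sheaves of any rank on a smooth projective
surface. The formula holds in integral Chow groups and integral homology, on
Quot schemes and on moduli stacks of slope stable or semistable sheaves, with
no smoothness assumption. For the Quot schemes of points of a vector bundle we
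obtain a basis of Nakajima type and determine the rational cohomology ring. As
an application we prove the rational form of the Atiyah--Jones conjecture for
stable bundles of coprime rank and degree on K3 surfaces.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth complex projective surface with canonical class $K$. The
rational cohomology of the Hilbert schemes $X^{[n]}$ is well understood.
G\"ottsche \cite{Go} found the Betti numbers. Nakajima \cite{Na} and Grojnowski
\cite{Gr} constructed operators $\fq_m$ which produce a basis. Lehn \cite{Le}
tied this basis to the cup product. His main theorem \cite[Thm.~3.10]{Le}
computes the derivative $\fq_m'=[\fd,\fq_m]$, where $\fd$ is multiplication by
$c_1(\ko_X^{[n]})$:
\begin{equation}\label{lehn}
\fq_m'=\frac m2\sum_{\nu}\fq_\nu\fq_{m-\nu}+\frac{m(|m|-1)}2\,K\fq_m
\qquad(m\ne0).
\end{equation}
Here and below, operators act on the homology of the product of the moduli
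space with $X$. Thus the two factors in a product modify a sheaf at the same
point.

In rank $r>1$ there are two substitutes for $X^{[n]}$. One is the scheme $Q_n$
of length $n$ quotients of a vector bundle $E$ of rank $r$, which is singular
for $n\geq2$. The other is the moduli space of torsion free sheaves of rank
$r$, which is singular in general. This raises the following problem:

\emph{Find the analogue of \eqref{lehn} in arbitrary rank without assuming
smoothness, and use it to describe the tautological classes.}

In rank one, Lehn's results have been carried much further. Li, Qin and Wang
\cite{LQW} showed that tautological classes generate the cohomology ring.
Maulik and Negu\c t \cite{MN} lifted \eqref{lehn} to Chow groups with rational
coefficients. Li and Shi \cite{LS} and Mozgovoy \cite{Mo2} gave closed formulas
for all Chern character operators.

In higher rank, Baranovsky \cite{Ba} constructed oscillator operators on smooth
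moduli spaces. Schiffmann and Vasserot \cite{SV} and Maulik and Okounkov
\cite{MO} described the equivariant cohomology of framed sheaves on the plane
by a $W$-algebra. Negu\c t \cite{Ne1,Ne2} constructed an action of a deformed
$W$-algebra on the $K$-theory of smooth moduli spaces of sheaves on projective
surfaces. Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} determined the
algebra of Hecke operators acting on tautological classes with rational
coefficients. For the Quot schemes, Mozgovoy \cite{Mo1} computed the classes in
the Grothendieck ring of varieties.

We construct operators $\fq_{m,k}$, for $m\in\IZ$ and $1\le k\le r$, in both of
the situations above. They act on Chow groups and on homology, with integer
coefficients. Let $\delta_m$ be $1$ for $m=0$ and $0$ otherwise, and put
$$\fq_m=\fq_{m,1},\qquad
\fW_m(y)=\delta_m\,y^r-\sum_{k=1}^r\fq_{m,k}\,y^{r-k}.$$
Our main result, Theorem \ref{main}, says that the derivatives of these $r$
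series of operators are given by the closed system
\begin{equation}\label{lax}
\fW_m(y)'=\Big(my+\tbinom m2K\Big)\fW_m(y)
+\sum_{\nu>0}\nu\Big(\fq_\nu\,\fW_{m-\nu}(y)
-\fW_{m+\nu}(y-\nu K)\,\fq_{-\nu}\Big).
\end{equation}
For the Hilbert schemes, $\fW_m(y)=\delta_my-\fq_m$, and \eqref{lax} reduces to
\eqref{lehn}. The operators have the following applications.

1. All Chern classes of the universal sheaf act by explicit polynomials in $K$
and the $\fq_{m,k}$ (Theorem \ref{segre}).

2. The $\fq_{m,k}$ with $m>0$ produce a basis of
$\bigoplus_nH_*(Q_n;\IQ)$, for every surface and every vector bundle. The ring
$H^*(Q_n;\IQ)$ has an explicit basis of tautological monomials. Its structure
constants are computed from $H^*(X;\IQ)$, $K$ and $c(E)$ by a residue formula
(Theorems \ref{betti} and \ref{ring}, Corollary \ref{algorithm}).

3. On K3 surfaces, and on rational surfaces with a suitable polarisation, we
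compute the rational cohomology of the moduli spaces of stable \emph{bundles}
of coprime rank and degree, in a range which grows linearly with $c_2$ (Theorem
\ref{AJ}).

The construction owes much to Negu\c t. The correspondences of Section
\ref{corr} and the triangular product defining $\fW_m$ are adapted from
\cite{Ne1,Ne2}. There the $K$-theoretic counterpart of the polynomiality of
$\fW_m$ is proved for smooth moduli spaces, and \cite{MN} uses the same
geometry. What allows us to drop smoothness and to keep integer coefficients is
a residual intersection formula, Lemma \ref{residual}. We do not compute the
commutators of the $\fq_{m,k}$ with one another, and the basis theorem is
proved only for Quot schemes and rational coefficients.

Section 1 introduces the incidence schemes. Section 2 defines the operators and
computes the Betti numbers of $Q_n$. Section 3 proves \eqref{lax}. Section 4
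treats the ring structure.

\section{Preliminaries}

Throughout, $X$ is a smooth irreducible projective surface over $\IC$, and
$r\geq1$. We write $\pr$ for a projection $T\times X\to T$, and we often omit
pull-backs of bundles and of cohomology classes.

\subsection{Moduli spaces}

Let $M_n$, $n\in\IZ$, be one of the following two series of spaces.
\begin{itemize}
\item[(Q)] $M_n=Q_n$ is the Quot scheme of length $n$ quotients of a vector
bundle $E$ of rank $r$ on $X$. It carries a universal sequence
$0\to\ks\to E\to\kq\to0$.
\item[(S)] $M_n$ is the stack of slope stable, or of slope semistable, torsion
free sheaves of rank $r$ with fixed $c_1$ and with $c_2=n$, for a fixed
polarisation. It carries a universal sheaf $\ks$.
\end{itemize}
In both cases $M_n=\emptyset$ for $n\ll0$; in case (S) this is Bogomolov's
inequality. All our spaces are quasi-projective schemes or quotient stacks of
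such by general linear groups.

The symbol $\sH(T)$ stands for the Chow group or for the Borel--Moore homology
of $T$, with integer or rational coefficients. For quotient stacks we use the
equivariant groups of \cite{EG}. Put
$$\IH=\bigoplus_n\sH(M_n\times X).$$

The sheaf $\ks$ is flat over $M_n$ and has torsion free fibres. Hence it is the
cokernel of an injective map of vector bundles $A_n\to B_n$ on $M_n\times X$.
We fix such a complex $V_n=[A_n\to B_n]$ for every $n$.

\subsection{Projective bundles of complexes}

For a virtual bundle $V$ let
$$P_V(y)=\sum_{i\ge0}(-1)^ic_i(V)\,y^{\rk V-i}.$$
All functions of $y$ are expanded at infinity, and $\Res_y$ is the coefficient
of $y^{-1}$. It is invariant under translations of $y$.

Let $V=[A\to B]$ be a map of vector bundles on $T$, regarded also as the
virtual bundle $B-A$. We attach two spaces to it.
\begin{itemize}
\item $\IP^+(V)$ is the zero scheme of $A\to\kl$ in the bundle $\IP(B)$ of line
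quotients $B\to\kl$. Put $\lambda=c_1(\kl)$.
\item $\IP^-(V)$ is the zero scheme of $\ell\to B$ in the bundle of lines
$\ell\subset A$. Put $\mu=c_1(\ell)$.
\end{itemize}
Let $\pi$ be either projection to $T$. Define $\pi^!:\sH(T)\to\sH(\IP^\pm(V))$
as flat pull-back to the projective bundle, followed by the localised top Chern
class of the defining section \cite[\S14.1]{Fu}. For $\IP^-(V)$ we multiply by
the sign $(-1)^{\rk V-1}$.

The two top Chern classes are $P_A(\lambda)$ and $(-1)^{\rk B}P_B(\mu)$. So the
push-forward formula for projective bundles gives, for any polynomial $g$,
\begin{equation}\label{push}
\pi_*(g(\lambda)\cap\pi^!\xi)=\Res_y\frac{g(y)}{P_V(y)}\cap\xi,\qquad
\pi_*(g(\mu)\cap\pi^!\xi)=\Res_y\,g(y)P_V(y)\cap\xi.
\end{equation}
The maps $\pi^!$ are bivariant classes \cite[Ch.~17]{Fu}, \cite{FM}. They are
defined after any base change, and they commute with Chern classes, proper
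push-forward and refined Gysin maps.

\subsection{Incidence schemes}

Let $Z_n$ be the space of exact sequences
$$0\to\ks'\to\ks\to\Gamma_*\kl\to0$$
with $\ks$ in $M_n$ and $\ks'$ in $M_{n+1}$. Here $\Gamma$ is the graph of a
map from the base to $X$, and $\kl$ is a line bundle on the base. We call such
a sequence a \emph{step}, and $\lambda=c_1(\kl)$ its class.

\begin{lemma}\label{steps}---
$Z_n\cong\IP^+(V_n)$ and $Z_n\cong\IP^-(V_{n+1})$. Under the second isomorphism
$\ell=\kl\otimes\omega_X$, so that $\mu=\lambda+K$.
\end{lemma}

\begin{proof}
A step does not affect slope stability or semistability. The first isomorphism
is then the definition of $Z_n$.

For the second, we have $\Gamma^!\ks'=L\Gamma^*\ks'\otimes\omega_X^{-1}[-2]$.
Hence $\Hom(\Gamma_*\kl,\ks')=0$, and $\Ext^1(\Gamma_*\kl,\ks')$ consists of
the maps $\kl\otimes\omega_X\to\Gamma^*A_{n+1}$ whose composite to
$\Gamma^*B_{n+1}$ vanishes. The extension has torsion free fibres if and only
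if it splits on no fibre, that is, if and only if this map is the inclusion of
a subbundle. In case (Q), the inclusion $\ks'\to E$ extends uniquely to $\ks$,
because $\Ext^i(\Gamma_*\kl,E)=0$ for $i\le1$. The extension is injective on
the fibres, as these are torsion free.
\end{proof}

On $Z_n$ we therefore have two \emph{reduced} complexes,
$$V^+=[A_{n+1}/\ell\to B_{n+1}]\qquad\text{and}\qquad
V^-=[A_n\to\ker(B_n\to\kl)].$$
Over $Z_n$, the scheme $\IP^+(V^+)$ equals $\IP^+(V_{n+1})$, and parametrises a
further step below $\ks'$. Likewise $\IP^-(V^-)$ equals $\IP^-(V_n)$, and
parametrises a further step above $\ks$. The reduced complexes define pull-backs
$\bar\pi^!$ to these schemes.

Let $\lambda_1$ be the class of the given step and $\lambda_2$ that of the new
one. In both cases the section defining $\pi^!$ lies in the corank one
subbundle used for $\bar\pi^!$. Taking our sign into account, the excess
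intersection formula gives
\begin{equation}\label{excess}
\pi^!=(\lambda_2-\lambda_1-K)\,\bar\pi^!\ \text{ for }\IP^+,\qquad
\pi^!=(\lambda_2-\lambda_1+K)\,\bar\pi^!\ \text{ for }\IP^-.
\end{equation}

\section{The structure of the homology}

\subsection{Correspondences}\label{corr}

For $m\geq1$ consider the space of descending chains
$\ks_0\supset\dots\supset\ks_m$, or of ascending chains
$\ks_0\subset\dots\subset\ks_m$, made of $m$ steps at one and the same point
$x$. Let $\lambda_1,\dots,\lambda_m$ be the classes of the steps in this order.
Let $p$ and $\tau$ send a chain to $(\ks_0,x)$ and $(\ks_m,x)$. Both maps are
projective by Lemma \ref{steps}. Define $p^!$ by using $\pi^!$ for the first
step and $\bar\pi^!$ for each later step.

\begin{definition}---
For a polynomial $f$, the operator $\tau_*(f(\lambda_1,\dots,\lambda_m)\cap
p^!(\cdot))$ on $\IH$ is denoted by $\fe_m[f]$ for descending chains and by
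$\ff_m[f]$ for ascending chains.
\end{definition}

These operators commute with multiplication by $K$. Base change and
\eqref{excess} give
\begin{equation}\label{compose}
\begin{split}
\fe_b[g]\,\fe_a[f]&=\fe_{a+b}[(\lambda_{a+1}-\lambda_a-K)fg],\\
\ff_b[g]\,\ff_a[f]&=\ff_{a+b}[(\lambda_{a+1}-\lambda_a+K)fg].
\end{split}
\end{equation}
On the right, $f$ is evaluated on the first $a$ classes and $g$ on the last
$b$.

\begin{definition}\label{defW}---
Let $\fc(y)$ be the cap product with $P_\ks(y)$. Put $\fa_0=\fb_0=1$, and
$$\fa_m(y)=\fe_m\Big[\frac1{\lambda_1-y}\Big],\qquad
\fb_m(y)=\ff_m\Big[\frac1{y-\lambda_m}\Big]\qquad(m\geq1).$$
Define operators $\fq_{m,k}$, for $m\in\IZ$ and $k\geq1$, by
$$\fW_m(y):=\sum_{\substack{a,b\geq0\\a-b=m}}
\fa_a(y-bK)\,\fc(y-bK)\,\fb_b(y-bK)
=\delta_m\,y^r-\sum_{k\geq1}\fq_{m,k}\,y^{r-k}.$$
\end{definition}

On any given class the sum over $b$ is finite. The operator $\fq_{m,k}$ raises
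$n$ by $m$ and the complex dimension by $rm-k$. We write $\fq_m=\fq_{m,1}$.
Comparing coefficients of $y^{r-1}$ gives
$$\fq_m=\fe_m[1],\qquad\fq_{-m}=-\ff_m[1]\qquad(m>0),\qquad\fq_0=c_1(\ks).$$
We shall see in Theorem \ref{main} that $\fq_{m,k}=0$ for $k>r$.

An operator $\fo$ on $\IH$ and a class $\beta\in\sH(X)$ define an operator
$\fo(\beta):\xi\mapsto\pr_*\fo(\xi\times\beta)$ on $\bigoplus_n\sH(M_n)$. In
this notation $(\fq_a\fq_b)(\beta)$ is what Lehn writes as
$\fq_a\fq_b\delta(\beta)$.

\subsection{The Betti numbers of the Quot schemes}\label{quot}

In this subsection we are in case (Q) and use rational homology. Let
$\vacuum$ be the class of the point $Q_0$. Every integer $j\geq0$ can be
written uniquely as $j=rm-k$ with $m\geq1$ and $1\le k\le r$. Put
$$m(j)=m=\lfloor j/r\rfloor+1,\qquad\fp_j=\fq_{m,k}.$$
Everything in this subsection and in Section \ref{quotring} also holds, with
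the same proofs, for the choice $\fp_j=\fe_m[\lambda_1^{k-1}]$.

Let $J=(j_1,\dots,j_s)$ satisfy $\sum m(j_i)=n$, and put $|J|=\sum j_i$. Apply
$\fp_{j_1},\dots,\fp_{j_s}$ successively to $\vacuum$, at the points
$x_1,\dots,x_s$. This gives a map
$$\fp_J=\tau_*(f\cap p^!(\cdot)):H_*(X^s)\to H_{*+2|J|}(Q_n),\qquad
X^s\xleftarrow{\ p\ }Y_J\xrightarrow{\ \tau\ }Q_n.$$
Here $Y_J$ is a finite disjoint union of spaces of chains, and $f$ is a
polynomial in Chern classes. Up to sign, $\fp_J$ sends
$\beta_1\times\dots\times\beta_s$ to
$\fp_{j_s}(\beta_s)\cdots\fp_{j_1}(\beta_1)\vacuum$.

On $Y_J$ let $\Lambda^{(i)}_k=\sum\pm\lambda^k$. The sum runs over the steps of
the $i$-th operator, with the sign $+$ for descending steps and $-$ for
ascending steps.

\begin{lemma}\label{local}---
There are power series $w_j$ in variables $z_0,z_1,\dots$, of the form
$$w_j(z)=\delta_j+z_j+(\text{terms of order}\geq2),$$
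such that for every $J$ and every point $x\in X^s$
$$\deg\Big(\exp\Big(\sum_{i,k}z_k^{(i)}\Lambda_k^{(i)}\Big)f\cap p^![x]\Big)
=\prod_iw_{j_i}(z^{(i)}).$$
\end{lemma}

\begin{proof}
Over the fixed point $x$ the classes $K$ vanish. The derived restriction of a
sheaf $\Gamma_*\kl$ to any $x_i$ has class zero in $K$-theory, by the Koszul
resolution. Hence every sheaf in a chain has $P_\ks(y)=y^r$ at every $x_i$.

Put $\theta(u)=\exp(\sum_kz_ku^k)$. A step of class $\lambda$ contributes the
factor $\theta(\lambda)^{\pm1}$ to the exponential. The coefficient of each
monomial in the $z_k$ is a polynomial in $\lambda$. We push forward by
\eqref{push}, beginning with the last step of the last operator $\fp_j$. It
suffices to show that this operator contributes a scalar factor $w_j$ of the
stated form.

Consider a summand of Definition \ref{defW} with $b\geq1$. Pushing forward
along all its steps but the first leaves a polynomial $g(\mu)$ with scalar
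coefficients. The first step is ascending and not reduced, so it gives
$\Res_y g(y)y^r=0$.

The summand with $b=0$ is $\fe_m[\lambda_1^{k-1}]$. A reduced descending step
sends $g(\lambda_{i+1})$ to
$$\Res_y\frac{g(y)}{y^r(y-\lambda_i)}=(Dg)(\lambda_i),$$
where $Dg$ is the polynomial part of $g(y)/y^r$. Therefore
$$w_j=\Res_y\ y^{k-1-r}\,\theta\,D(\theta\,D(\cdots D(\theta)\cdots)),$$
with $m$ factors $\theta$. Since $D1=0$, the constant term is $\delta_j$, and
only the innermost factor contributes to the linear term. The coefficient of
$z_l$ is $\Res_yy^{k-1-r}D^{m-1}y^l$. This is $1$ if $l=rm-k$ and $0$
otherwise.
\end{proof}

\begin{theorem}\label{betti}---
The Betti numbers of the Quot schemes are given by
$$\sum_{n,i}b_i(Q_n)\,t^iq^n=\prod_{m\geq1}\prod_{k=1}^r\prod_{i=0}^4
\big(1-(-1)^it^{2(rm-k)+i}q^m\big)^{-(-1)^ib_i(X)}.$$
\end{theorem}

Thus they agree with the virtual Betti numbers which follow from \cite{Mo1}.
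The proof compares stalks over the symmetric product, as de Cataldo and
Migliorini \cite{dCM} do in rank one. We use one known fact: the total Betti
number of the punctual Quot scheme of rank $r$ and length $n$ is the number of
$r$-tuples of partitions of total size $n$ \cite[\S3]{NY}.

\begin{proof}
Let $\rho:Q_n\to S^nX$ be the support map. Let $J$ run through the
nondecreasing sequences with $\sum m(j_i)=n$, and let $G_J$ be the group of
permutations fixing $J$. The finite map
$$\nu_J:X^s\to S^nX,\qquad x\mapsto\sum_i m(j_i)\,x_i,$$
satisfies $\nu_Jp=\rho\tau$.

The bivariant class $f\cap p^!$ is a morphism $Rp_*\IQ\to\IQ[-2|J|]$ on $X^s$,
compatible with base change \cite{FM}. Apply $\nu_{J*}$, compose with $\tau^*$,
and average over $G_J$. This gives a morphism
$$\Phi:R\rho_*\IQ\longrightarrow\bigoplus_J(\nu_{J*}\IQ)^{G_J}[-2|J|].$$
We claim that $\Phi$ is an isomorphism. The theorem then follows by taking
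hypercohomology.

Consider the stalks at a cycle $\gamma=\sum n_xx$. On the left we get the
cohomology of $\rho^{-1}(\gamma)$, a product of punctual Quot schemes. On the
right we get a space with a basis indexed by the $G_J$-orbits in the sets
$\nu_J^{-1}(\gamma)$. Such an orbit amounts to the choice, for each $x$, of a
multiset of integers $j$ with $\sum m(j)=n_x$. Each value of $m$ is taken by
$r$ integers $j$, so the two stalks have the same dimension.

The transpose of $\Phi_\gamma$ sends an orbit to the average of the classes
$\tau_*(f\cap p^![(x_1,\dots,x_s)])$ over its points. On $\rho^{-1}(\gamma)$
the bundle $\pr_*\kq$ splits as $\bigoplus_x\kq_x$ according to supports, and
$$\tau^*\big(k!\,\ch_k(\kq_x)\big)=\sum_{i:\,x_i=x}\Lambda^{(i)}_k.$$
By Lemma \ref{local}, the image of the orbit pairs with
$\exp(\sum_{x,k}z_k^{(x)}k!\,\ch_k(\kq_x))$ to give
$\prod_iw_{j_i}(z^{(x_i)})$. Distinct orbits give distinct monomials in the
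series $w_j(z^{(x)})$. These series are algebraically independent, because their
linear terms are distinct variables. So the transpose of $\Phi_\gamma$ is
injective, hence bijective.
\end{proof}

\section{The boundary operator}

We return to the general situation: case (Q) or (S), and any of the theories
$\sH$. Let $\fd$ be the cap product with $-c_1(R\pr_*\ks)$. On $Q_n$ this class
is $c_1(\pr_*\kq)$, and on $X^{[n]}$ it is $c_1(\ko_X^{[n]})$. The
\emph{derivative} of an operator $\fo$ is $\fo'=[\fd,\fo]$.

\begin{theorem}\label{main}---
For all $m\in\IZ$ the following holds on $\IH$.
\begin{enumerate}
\item $\fW_m(y)$ is a polynomial in $y$. That is, $\fq_{m,k}=0$ for $k>r$.
\item $\displaystyle\fW_m(y)'=\Big(my+\tbinom m2K\Big)\fW_m(y)
+\sum_{\nu>0}\nu\Big(\fq_\nu\fW_{m-\nu}(y)
-\fW_{m+\nu}(y-\nu K)\,\fq_{-\nu}\Big).$
\end{enumerate}
\end{theorem}

Part 2 expresses $\fq_{m,k}'$ in terms of $m\,\fq_{m,k+1}$ and operators with
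second index at most $k$. Part 1 closes this system at $k=r$.

\subsection{A residual intersection formula}

Let $V=[A\to B]$ be a map of vector bundles on $T$. Let $B'$ be either $B$
itself or the kernel of a surjection $B\to\kl'$ onto a line bundle. Assume that
$A$ maps to $B'$, and put $\bar V=[A\to B']$. Consider
$$\pi:F=\IP^+(V)\to T,\qquad\pi_1:T_1=\IP^-(\bar V)\to T,\qquad
\pi_2:F_1=\IP^+([A/\ell\to B])\to T_1.$$
Forgetting $\ell$ gives a projective map $\psi:F_1\to F$. If $B'\ne B$, the
quotient $\kl'$ defines a section $\sigma:T\to F$, and we put
$\lambda'=c_1(\kl')$.

\begin{lemma}\label{residual}---
For every polynomial $h$ and every $\xi\in\sH(T)$ we have, in $\sH(F)$,
$$\Res_u\frac{h(u)P_{\bar V}(u)}{\lambda-u}\cap\pi^!\xi
=\psi_*\pi_2^!\big(h(\mu)\cap\pi_1^!\xi\big)
-\sigma_*\big(h(\lambda')\cap\xi\big).$$
The last term is omitted if $B'=B$.
\end{lemma}

\begin{proof}
\emph{Step 1: The formula holds after push-forward to $\IP(B)$.}
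Consider the polynomial $R(u,\lambda)=(P_A(\lambda)-P_A(u))/(\lambda-u)$. The
left side becomes the cap product of the pull-back of $\xi$ with
$$\Res_u\frac{h(u)P_{\bar V}(u)P_A(\lambda)}{\lambda-u}
=\Res_u\,h(u)R(u,\lambda)P_{\bar V}(u)-h(\lambda)P_{B'}(\lambda).$$
On $T_1$ we have $R(\mu,\lambda)=P_{A/\ell}(\lambda)$, which is the top Chern
class defining $\pi_2^!$. By \eqref{push}, the first term therefore gives the
push-forward of $\psi_*\pi_2^!(h(\mu)\cap\pi_1^!\xi)$. If $B'=B$, then
$P_{B'}(\lambda)=0$. Otherwise $\sigma(T)\subset\IP(B)$ is the regular zero
scheme of $B'\to\kl$, with top Chern class $P_{B'}(\lambda)$. This accounts for
the last term.

\emph{Step 2: Reduction to the universal map.}
Let $\widetilde T$ be the total space of $\mathcal Hom(A,B')$ over $T$, with its
tautological map $A\to B'$, and let $\widetilde F$ be the corresponding space
$F$. The given map is a section $s:T\to\widetilde T$, and $F,T_1,F_1$ arise by
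base change along $s$. The refined Gysin map $s^!$ commutes with all operations
in the formula, and sends the flat pull-back of $\xi$ to $\xi$. So it suffices
to prove the formula on $\widetilde T$ for this pull-back.

Let $\IG_m$ act with weight one on $A$, trivially on $B$ and $T$, and on
$\widetilde T$ so that the tautological map is equivariant. We prove the
formula equivariantly. By Step 1 it is enough to show that the push-forward
$$\iota_*:\sH^{\IG_m}(\widetilde F)\longrightarrow
\sH^{\IG_m}(\widetilde T\times_T\IP(B))=\sH(\IP(B))[\epsilon]$$
is injective, where $\epsilon$ is the equivariant parameter.

\emph{Step 3: Injectivity.}
Let $U=\IP(B)\setminus\sigma(T)$, or $U=\IP(B)$ if $B'=B$. Over $U$ the map
$B'\to\kl$ is surjective. So $\widetilde F|_U$ is a subbundle of
$\mathcal Hom(A,B')$ with quotient $A^\vee\otimes\kl$. Over $U$, the map
$\iota_*$ is thus multiplication by the equivariant top Chern class of this
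quotient. That class is a polynomial in $\epsilon$ with leading coefficient
$\pm1$, so multiplication by it is injective on $\sH(U)[\epsilon]$.

Consequently an element of $\ker\iota_*$ comes from the closed complement
$\widetilde F|_{\sigma(T)}=\widetilde T$. The map from
$\sH^{\IG_m}(\widetilde T)=\sH(T)[\epsilon]$ to $\sH(\IP(B))[\epsilon]$ is
$\sigma_*$. It is injective, as $\sigma$ is a section of a proper map. Hence
$\ker\iota_*=0$.
\end{proof}

\subsection{The derivative of $\fW_m$}

\begin{proof}[Proof of Theorem \ref{main}]
Ad 1: Fix a polynomial $g$ and a class $\xi\in\sH(M_n\times X)$. We must show
that $\Res_y\,g(y)\fW_m(y)\xi=0$. Put $b_0=\max(0,-m)$ and
$h_b(u)=g(u+bK)$. The residue equals $\sum_{b\geq b_0}R_b$, where
$$R_b=\Res_u\,h_b(u)\,\fa_{m+b}(u)\,\fc(u)\,\fb_b(u)\,\xi.$$

Let $T_b$ be the space of ascending chains of length $b$ starting in $M_n$, and
let $\xi_b=p^!\xi\in\sH(T_b)$. In particular $T_0=M_n\times X$ and $\xi_0=\xi$.
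On $T_b$ let $V$ be the pull-back of $V_{n-b}$. Let $\bar V$ be the reduced
complex $V^-$ of the last step if $b\geq1$, and let $\bar V=V$ if $b=0$. For
$b\geq1$ we have $P_{\bar V}(u)=P_V(u)/(u-\lambda_b)$. So in all cases
$$\fc(u)\,\fb_b(u)\,\xi=\tau_*(P_{\bar V}(u)\cap\xi_b),\qquad
T_{b+1}=\IP^-(\bar V),\qquad\xi_{b+1}=\pi_1^!\xi_b.$$

For $i\geq0$ define $\fD_i:\bigoplus_l\sH(Z_l)\to\IH$ as follows. Continue the
given step downwards by $i$ steps, pulling back by $\bar\pi^!$ each time, and
then push forward to the smallest sheaf and the point. For $b>b_0$ let
$\tau_b:T_b\to Z_{n-b}$ record the last step, and put
$$\Theta_b=\fD_{m+b-1}\,\tau_{b*}\big(h_b(\lambda_b)\cap\xi_b\big).$$
Put $\Theta_{b_0}=0$. We claim that
\begin{equation}\label{telescope}
R_b=\Theta_{b+1}-\Theta_b\qquad(b\geq b_0).
\end{equation}
Since $T_b$ is empty for large $b$, this proves part 1. Note that
$h_b(\mu)=h_{b+1}(\lambda_{b+1})$ on $T_{b+1}$, by Lemma \ref{steps}.

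If $m+b=0$, then $b=b_0$. In this case \eqref{push} gives
$$R_b=\tau_*\pi_{1*}\big(h_b(\mu)\cap\xi_{b+1}\big)=\Theta_{b+1}.$$

Now let $a=m+b\geq1$, and apply Lemma \ref{residual} on $T=T_b$. The space
$F=\IP^+(V)$ parametrises the first descending step of $\fa_a$. Let
$\kappa:F\to Z_{n-b}$ record this step. By base change,
$$R_b=\fD_{a-1}\,\kappa_*\Big(\Res_u
\frac{h_b(u)P_{\bar V}(u)}{\lambda-u}\cap\pi^!\xi_b\Big).$$
For $b\geq1$ the section $\sigma$ undoes the last ascending step, so
$\kappa\sigma=\tau_b$ and $\lambda'=\lambda_b$. Hence the last term of the lemma
contributes $-\Theta_b$. For $b=0$ this term is absent.

The space $F_1$ parametrises a chain in $T_{b+1}$ together with a downward
continuation of its last step. The map $\pi_2^!$ is the base change along
$\tau_{b+1}$ of the reduced pull-back defined by $V^+$, and $\kappa\psi$
records the new step. Therefore
$$\fD_{a-1}\,\kappa_*\psi_*\pi_2^!=\fD_a\,(\tau_{b+1})_*,$$
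and the first term of the lemma contributes $\Theta_{b+1}$. This proves
\eqref{telescope}.

Ad 2: A descending step increases $-c_1(R\pr_*\ks)$ by its class. Hence
$$\fe_a[f]'=\fe_a\Big[f\sum_i\lambda_i\Big],\qquad
\ff_b[f]'=-\ff_b\Big[f\sum_i\lambda_i\Big],\qquad\fc(u)'=0.$$
Put $\omega_a(u)=au+\binom a2K$. Summation by parts gives
\begin{align*}
\sum_{i=1}^a\lambda_i&=\omega_a(u)+a(\lambda_1-u)
+\sum_{i=1}^{a-1}(a-i)(\lambda_{i+1}-\lambda_i-K),\\
-\sum_{i=1}^b\lambda_i&=-\omega_b(u)+b(u-\lambda_b)
+\sum_{i=1}^{b-1}i\,(\lambda_{i+1}-\lambda_i+K).
\end{align*}
By \eqref{compose}, it follows that
$$\fa_a(u)'=\omega_a(u)\fa_a(u)+\sum_{\nu=1}^a\nu\,\fq_\nu\fa_{a-\nu}(u),
\qquad
\fb_b(u)'=-\omega_b(u)\fb_b(u)-\sum_{\nu=1}^b\nu\,\fb_{b-\nu}(u)\fq_{-\nu}.$$
Apply the Leibniz rule to Definition \ref{defW}, with $u=y-bK$ and $a=m+b$. The
difference $\omega_a(u)-\omega_b(u)$ equals $my+\binom m2K$, independently of
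$b$. The terms with $\fq_\nu$ add up to $\nu\,\fq_\nu\fW_{m-\nu}(y)$. Since
$u=(y-\nu K)-(b-\nu)K$, the terms with $\fq_{-\nu}$ add up to
$-\nu\,\fW_{m+\nu}(y-\nu K)\fq_{-\nu}$.
\end{proof}

\subsection{The rank one case}

The following identification is known, see \cite{MN}. We include the argument
in order to fix the signs.

\begin{proposition}---
For $E=\ko_X$, the $\fq_m$ are Nakajima's operators in the normalisation of
\cite{Le}, and Theorem \ref{main} gives \eqref{lehn}.
\end{proposition}

\begin{proof}
Here $\fq_0=c_1(\ks)=0$. Let $m>0$. As the Hilbert schemes are smooth,
$\fq_{\pm m}$ is induced by the image under $p^!$ of a fundamental class. This
pushes forward to a cycle of dimension $2n+m+1$ on the set of triples
$(\zeta',x,\zeta)\in X^{[n+m]}\times X\times X^{[n]}$ for which
$\zeta\subset\zeta'$ and the two subschemes differ only at $x$.

By \cite[\S1.2]{Le} this set has dimension $2n+m+1$, and its only component of
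that dimension is the one defining Nakajima's operator. At a general point of
this component, $x\notin\zeta$ and $\zeta'_x$ is curvilinear. There is then a
unique chain between $\zeta$ and $\zeta'$. Curvilinear ideals have two
generators, so near this chain the space of chains is an open subset of a tower
of $m-1$ bundles of projective lines. It is thus smooth of the expected
dimension, and the multiplicity is $1$, apart from our signs.

These signs multiply to $(-1)^{m-1}$ for $\ff_m[1]$. So $\fq_{-m}$ is $(-1)^m$
times the transposed correspondence, as in \cite{Le}.

By part 1 of the theorem, $\fW_m(y)=\delta_my-\fq_m$. The constant term of
part 2 is
$$\fq_m'=\frac{m(|m|-1)}2K\fq_m
+\sum_{\nu>0}\nu\,(\fq_\nu\fq_{m-\nu}-\fq_{m+\nu}\fq_{-\nu}).$$
For $m\ne0$ the operators $\fq_\nu$ and $\fq_{m-\nu}$ commute in rational
cohomology \cite{Na}, and this is \eqref{lehn}.
\end{proof}

\section{The ring structure}

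\subsection{The Chern classes of the universal sheaf}

Fix $n$ and consider the matrix
$$\mathsf W=\big(\fW_{j-i}(y-jK)\big)_{i,j\geq0}.$$
It acts on the finite direct sum
$\bigoplus_{j\geq0}\sH(M_{n-j}\times X)((y^{-1}))$. It has the form
$y^r(1+O(y^{-1}))$, so it is inverted by a geometric series.

\begin{theorem}\label{segre}---
On $\sH(M_n\times X)$ we have $\fc(y)^{-1}=(\mathsf W^{-1})_{00}$. In
particular, every Chern class of $\ks$ acts by an explicit noncommutative
polynomial with integer coefficients in $K$ and the $\fq_{m,k}$, $1\le k\le r$.
\end{theorem}

\begin{proof}
Definition \ref{defW} says that
$$\mathsf W_{ij}=\sum_{l\geq i,j}\fa_{l-i}(y-lK)\,\fc(y-lK)\,\fb_{l-j}(y-lK).$$
Thus $\mathsf W=\mathsf{ACB}$, where $\mathsf A$ is upper unitriangular,
$\mathsf B$ is lower unitriangular, and $\mathsf C$ is diagonal with entries
$\fc(y-lK)$. The $(0,0)$ entry of $\mathsf B^{-1}\mathsf C^{-1}\mathsf A^{-1}$
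is $\fc(y)^{-1}$. By Theorem \ref{main}, only the $\fq_{m,k}$ with $k\le r$
occur in $\mathsf W$.
\end{proof}

For $r=1$ and the equivariant plane, $\mathsf W$ is the Lax matrix of Nazarov
and Sklyanin \cite{NS}. Lax operators of higher level for the plane are studied
by Mickler \cite{Mi}.

\subsection{The cohomology ring of the Quot schemes}\label{quotring}

We use the notation of Section \ref{quot}. For $\alpha\in H^*(X;\IQ)$ and
$k\geq0$ define the tautological class
$$g_k(\alpha)=k!\,\pr_*\big([\ch(\kq)\,\td(X)]_{k+2}\cdot\alpha\big)
\in H^{2k+|\alpha|}(Q_n;\IQ).$$
By Riemann--Roch, a descending step of class $\lambda$ at the point $x$ adds
$\lambda^k\,x^*\alpha$ to $g_k(\alpha)$.

Choose a homogeneous basis of $H^*(X;\IQ)$ containing $1$, and let
$\alpha^\vee\in H_*(X;\IQ)$ denote the elements of the dual basis. Consider
pairs $(j,\alpha)$ with $j\geq0$ and $\alpha$ in the basis, and call $(0,1)$
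the \emph{trivial} pair. Let $\mathcal I_n$ be the set of multisets of pairs
with $\sum m(j)=n$ in which no pair with $|\alpha|$ odd is repeated. Order each
$I\in\mathcal I_n$ in any way, and put
$$v_I=\prod_{(j,\alpha)\in I}\fp_j(\alpha^\vee)\cdot\vacuum,\qquad
g_I=\prod_{(j,\alpha)\in I\text{ nontrivial}}g_j(\alpha).$$

\begin{theorem}\label{ring}---
The classes $v_I$, $I\in\mathcal I_n$, form a basis of $H_*(Q_n;\IQ)$. The
classes $g_I$ form a basis of $H^*(Q_n;\IQ)$. In particular, the ring
$H^*(Q_n;\IQ)$ is generated by the $g_k(\alpha)$ with $k<rn$.
\end{theorem}

\begin{proof}
By Theorem \ref{betti}, the total Betti number of $Q_n$ is $|\mathcal I_n|$. So
it suffices to show that the matrix $\langle g_{I'},v_I\rangle$ is invertible.
Let $h(I)=\sum|\alpha|$, and let $l(I)$ be the number of nontrivial pairs in
$I$.

Write $I=((j_i,\alpha_i))_{i\le s}$ and $g_{I'}=\prod_cg_{k_c}(\alpha'_c)$. On
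$Y_J$ we have $\tau^*g_k(\alpha)=\sum_i\Lambda_k^{(i)}\alpha^{(i)}$, where
$\alpha^{(i)}$ is pulled back from the $i$-th factor of $X^s$. Therefore
$$\langle g_{I'},v_I\rangle=\pm\sum_\phi\Big\langle\Psi_\phi\cdot
\prod_c\alpha_c'^{\,(\phi(c))},\
\alpha_1^\vee\times\dots\times\alpha_s^\vee\Big\rangle.$$
Here $\phi$ runs through the maps from the set of indices $c$ to
$\{1,\dots,s\}$. The class $\Psi_\phi\in H^*(X^s;\IQ)$ is the Poincar\'e dual of
$p_*(\prod_c\Lambda^{(\phi(c))}_{k_c}f\cap p^![X^s])$.

If $h(I')>h(I)$, all terms vanish for degree reasons. If $h(I')=h(I)$, only the
component of $\Psi_\phi$ in $H^0$ contributes. By Lemma \ref{local} this
component is
$$\prod_{i=1}^s\Big(\prod_{c:\,\phi(c)=i}\frac{\partial}{\partial z_{k_c}}\Big)
w_{j_i}\Big|_{z=0}.$$
An index $i$ outside the image of $\phi$ contributes the factor
$w_{j_i}(0)\langle1,\alpha_i^\vee\rangle$. This vanishes unless the $i$-th pair
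is trivial. So the pairing is zero if $l(I')<l(I)$.

If $l(I')=l(I)$, only bijections $\phi$ onto the set of nontrivial pairs
contribute. The term of such a $\phi$ vanishes unless
$(k_c,\alpha'_c)=(j_{\phi(c)},\alpha_{\phi(c)})$ for all $c$, which forces
$I'=I$. For $I'=I$ the surviving maps differ by permutations of equal pairs of
even degree, and they all contribute the same number $\pm1$.

Thus the matrix is triangular for the lexicographic order on $(h,-l)$, with
nonzero diagonal entries.
\end{proof}

To compute products it remains to evaluate arbitrary tautological monomials on
a basis. We use the basis given by $\fp_j=\fe_m[\lambda_1^{k-1}]$. Let
$m_1+\dots+m_s=n$. Divide the variables $u_1,\dots,u_n$ into consecutive blocks
of sizes $m_1,\dots,m_s$, and let $i(a)$ be the block containing $u_a$. Let
$\Delta_{ii'}\in H^4(X^s)$ be the class of the diagonal $x_i=x_{i'}$, with
$\Delta_{ii}=c_2(X)^{(i)}$. Put
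$$\zeta_{ii'}(u)=1-\frac{\Delta_{ii'}}{u^2-K^{(i)}u+c_2(X)^{(i)}}.$$

\begin{corollary}\label{algorithm}---
Let $f_i$ be a polynomial in the variables of the $i$-th block. Apply
$\fe_{m_1}[f_1],\dots,\fe_{m_s}[f_s]$ successively to $\vacuum$, with argument
$\beta\in H_*(X^s;\IQ)$. The value of $\prod_cg_{k_c}(\alpha_c)$ on the
resulting class is
$$\int_\beta\Res_{u_1}\cdots\Res_{u_n}
\frac{\prod_if_i\cdot\prod_c\big(\sum_au_a^{k_c}\alpha_c^{(i(a))}\big)\cdot
\prod_{a<b}\zeta_{i(a)i(b)}(u_b-u_a)}
{\prod_aP_E(u_a)^{(i(a))}\cdot\prod_{a:\,i(a)=i(a+1)}(u_{a+1}-u_a-K^{(i(a))})},$$
expanded for $|u_n|\gg\dots\gg|u_1|$. In particular, the ring $H^*(Q_n;\IQ)$ is
explicitly determined by $r$, $n$, the ring $H^*(X;\IQ)$ with its orientation,
and the classes $K$ and $c(E)$.
\end{corollary}

\begin{proof}
Before the $b$-th step the sheaf has the class $E-\sum_{a<b}\Gamma_{a*}\kl_a$.
By Riemann--Roch without denominators \cite[\S15.3]{Fu}, the derived
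restriction of $\Gamma_{a*}\kl_a$ to the point $x_i$ has
$P(y)=\zeta_{i(a)i}(y-\lambda_a)$. Passing to the reduced complex $V^+$
multiplies $P_V(y)$ by $y-\lambda_{b-1}-K$. Now apply \eqref{push} to each
step, beginning with the last.

By Theorem \ref{ring}, these numbers determine the expansion of every product
$g_Ig_{I'}$ in the basis. The classes $\Delta_{ii'}$ and $c_2(X)$ are determined
by the oriented ring $H^*(X;\IQ)$.
\end{proof}

\subsection{Stable bundles on K3 surfaces and rational surfaces}

Let $H$ be a polarisation. Assume that $X$ is a K3 surface, or a rational
surface with $K\cdot H<0$. Fix $r\geq2$ and $c_1$ with $\gcd(r,c_1\cdot H)=1$.
Let $\overline N_n$ be the moduli space of stable sheaves with these invariants
and $c_2=n$. Let $N_n\subset\overline N_n$ be the open subset of vector bundles,
and choose $n_0$ with $N_{n_0}\neq\emptyset$.

The space $\overline N_n$ is smooth and projective, of dimension $2rn$ plus a
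constant, and it has a universal sheaf $\ku$ \cite[Ch.~4]{HL}. Its rational
cohomology ring is generated by the K\"unneth components of the Chern classes
of any universal sheaf. This is due to Beauville \cite{Be} for the rational
surfaces and to Markman \cite{Ma} for K3 surfaces.

Write $c_1(\ku)=c_1+r\eta$ with $\eta\in H^2(\overline N_n;\IQ)$, and put
$$\kappa_l(\alpha)=\pr_*\big([\ch(\ku)\,e^{-\eta}]_{l+2}\cdot\alpha\big)
\in H^{2l+|\alpha|}(\overline N_n;\IQ)\qquad(l\geq0).$$
These classes do not depend on the choice of $\ku$, and they still generate.
Indeed, by coprimality there is a class $v\in K(X)$ with $\chi(v\otimes\ks)=1$
for $\ks\in\overline N_n$. Normalise $\ku$ by
$c_1(R\pr_*(v\otimes\ku))=0$. Riemann--Roch then expresses $\eta$ linearly in
the $\kappa_l(\alpha)$.

\begin{theorem}\label{AJ}---
In degrees $\le n-n_0$, the ring $H^*(N_n;\IQ)$ agrees with the polynomial ring
on the classes $\kappa_l(\alpha)$. Here $0\le l\le r-2$, the class $\alpha$
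runs through a homogeneous basis of $H^*(X;\IQ)$, and $\kappa_0(1)$ is omitted.
\end{theorem}

This polynomial ring is the rational cohomology of the space of irreducible
connections modulo gauge equivalence. So the theorem is the rational form of
the conjecture of Atiyah and Jones \cite{AJ} for these moduli spaces. The
conjecture is known, with integer coefficients, for $S^4$ \cite{BHMM}, for ruled
surfaces \cite{HM} and in rank two for rational surfaces \cite{Ga}. We know of
no earlier proof for K3 surfaces. Coskun and Woolf \cite{CW} used the
stratification below to study stable classes in the Grothendieck ring. Theorem
\ref{ring} lets us work with actual Betti numbers.

\begin{proof}
Define numbers $p_d$ and $p_d^\circ$ by
$$\sum_dp_dt^d=\prod_{(l,i)\neq(0,0)}(1-t^{2l+i})^{-b_i(X)},\qquad
\sum_dp^\circ_dt^d=\prod_{\substack{(l,i)\neq(0,0)\\ l\le r-2}}
(1-t^{2l+i})^{-b_i(X)},$$
where $l\geq0$ and $i\in\{0,2,4\}$. We need three estimates.

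(a) \emph{The image of $H^i(\overline N_n)\to H^i(N_n)$ is spanned by monomials
in the classes of the theorem. So it has dimension at most $p_i^\circ$.} On
$N_n\times X$ the sheaf $\ku$ is locally free of rank $r$. Hence the components
of $\ch(\ku)e^{-\eta}$ of degree greater than $r$ are polynomials in the lower
ones.

(b) \emph{We have $b_i(\overline N_n)\geq p_i$ for $i\le2(n-n_0)+1$.} Choose
$E\in N_{n_0}$, and map its Quot scheme $Q_{n-n_0}$ to $\overline N_n$ by taking
kernels. The class $\ch(\ku)e^{-\eta}$ pulls back to $\ch(E)-\ch(\kq)$. By
Theorem \ref{ring} the map is therefore surjective on cohomology. Every
nontrivial pair $(j,\alpha)$ satisfies $2j+|\alpha|\geq2m(j)$, and all degrees
are even. So the same theorem gives $b_i(Q_{n-n_0})=p_i$ in the stated range.

(c) \emph{Let $H^i_\partial$ be the cohomology of $\overline N_n$ with supports
in $\overline N_n\setminus N_n$. Then}
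$$\dim H^i_\partial\le\sum_{j\geq1}\sum_ab_a(Q_j)\,b_{i-4rj+a}(N_{n-j}).$$
To see this, stratify by the length $j$ of $\ks^{\vee\vee}/\ks$. The relative
Quot scheme of length $j$ of the universal bundle over $N_{n-j}$ maps properly
and bijectively onto the $j$-th stratum. By Theorem \ref{ring}, the cohomology
of its fibres over $N_{n-j}$ is spanned by global classes. So by Leray--Hirsch
the stratum has compactly supported cohomology
$H_c^*(N_{n-j})\otimes H^*(Q_j)$. Now add over the strata, and use Poincar\'e
duality on $\overline N_n$ and on $N_{n-j}$.

We prove by induction on $d$ that, for all $n\geq n_0+d$, the map
$H^d(\overline N_n)\to H^d(N_n)$ is surjective and $b_d(N_n)=p_d^\circ$. By (a)
this implies the theorem.

Let $i\le d+1$. By Theorem \ref{betti}, only terms with $a\le2(r+1)j$ occur in
(c). For these, $i-4rj+a\le d+1-2j$, which is less than $d$ and at most
$n-j-n_0$. So the induction hypothesis applies to all terms. Theorem \ref{betti}
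also gives
$$\sum_{j\geq0}\sum_ab_a(Q_j)\,t^{4rj-a}
=\prod_{m\geq1}\prod_{k=1}^r\prod_{i'}(1-t^{2(rm+k-2)+4-i'})^{-b_{i'}(X)}
=\frac{\sum_e p_et^e}{\sum_e p_e^\circ t^e},$$
because $rm+k-2$ runs once through all integers $\geq r-1$. Hence
$\dim H^i_\partial\le p_i-p_i^\circ$.

Now consider the exact sequence
$$H^i_\partial\to H^i(\overline N_n)\to H^i(N_n)\to H^{i+1}_\partial.$$
For $i\le d+1$, the bound just proved and the bounds (a) and (b) must all be
equalities, and $H^i_\partial\to H^i(\overline N_n)$ must be injective. The case
$i=d+1$ shows that $H^d(\overline N_n)\to H^d(N_n)$ is surjective. The case
$i=d$ shows that its image has dimension $p_d^\circ$.
\end{proof}

\end{document}
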